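\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\N{\mathbb N}
\def\M{\mathcal M}
\def\G{\mathcal G}
\def\cP{\mathcal P}
\def\cW{\mathcal W}
\def\cC{\mathcal C}
\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[Equilibrium states with arbitrary critical set]{Natural equilibrium states for smooth interval maps with arbitrary critical set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37D35, 37D25, 37E05}
\keywords{Equilibrium states, geometric pressure, interval maps, flat critical points}

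\begin{document}

\begin{abstract}
We study the geometric potentials $-t\log|Df|$ for transitive interval maps with no hypothesis on the critical set. For every such $C^\infty$ map, and every $t$ between the condensation and freezing points, there is a unique equilibrium state and the pressure is real analytic at $t$. If the map is topologically mixing, the equilibrium state mixes exponentially. The same holds for $C^{1+}$ multimodal maps with non-flat critical points, without any condition on the Schwarzian derivative. For $C^r$ maps the conclusions hold above an explicit entropy threshold, and we show that the constant in this threshold is optimal.
\end{abstract}

\maketitle

\section{Introduction}

The thermodynamic formalism of a uniformly expanding map rests on a finite Markov coding and on bounded distortion. Critical points destroy both. For multimodal maps of the interval they can be recovered by inducing: the finiteness of the critical set controls the combinatorics, and the Koebe Lemma controls the distortion. A general smooth map may have flat critical points, or infinitely many, and then these tools are not available. The purpose of this paper is to show that the theory of the geometric potentials does not need them.

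Let $I=[0,1]$. A map $f:I\to I$ is $C^{1+}$ if $Df$ is H\"older continuous. For real $r>1$ and $k=\lceil r\rceil-1$, we call $f$ a $C^r$ map if $D^kf$ exists and is $(r-k)$-H\"older; for integer $r$ this is weaker than the usual meaning. A \emph{critical point} is a zero of $Df$. We write $\M_f$ for the set of invariant probability measures, $h(\mu)$ for entropy and $\lambda(\mu)=\int\log|Df|\,d\mu$ for the Lyapunov exponent.

\begin{defi}
The \emph{free energy} of $\mu\in\M_f$ at $t\in\R$ is $h(\mu)-t\lambda(\mu)$, and the \emph{pressure} is
\[p(t):=\sup\{h(\mu)-t\lambda(\mu):\mu\in\M_f\}.\]
A measure attaining the supremum is an \emph{equilibrium state} for $-t\log|Df|$.
\end{defi}

Let $\G$ be the class of topologically transitive $C^{1+}$ maps $f:I\to I$ which satisfy \emph{at least one} of the following conditions:
\begin{enumerate}
\item[a)] $f$ is $C^\infty$;
\item[b)] there are finitely many critical points, and on each side of each critical point $c$ we have, locally, $|Df(x)|=|x-c|^{\ell-1}e^{w(x)}$ with $\ell>1$ and $w$ H\"older;
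\item[c)] there are finitely many critical points, and $|Df|^{-1/2}$ is convex on every interval containing none of them.
\end{enumerate}

\begin{rem}
Condition a) places no restriction on the critical set. Condition b) holds if $f=f(c)\pm|\phi|^{\ell}$ near each critical point $c$, for a $C^{1+}$ diffeomorphism $\phi$ vanishing at $c$. Periodic orbits with multiplier $\pm1$ are allowed.
\end{rem}

Let $\lambda_m$ and $\lambda_M$ be the infimum and supremum of $\lambda$ on $\M_f$. The \emph{condensation} and \emph{freezing} points are
\[t^-:=\inf\{t:p(t)>-\lambda_Mt\},\qquad t^+:=\sup\{t:p(t)>-\lambda_mt\}.\]
They satisfy $t^-<0<t^+$, and $p$ is linear for $t\le t^-$ and for $t\ge t^+$.

We say that $\mu\in\M_f$ is \emph{exponentially mixing} if $\int\varphi\cdot\psi\circ f^n\,d\mu-\int\varphi\,d\mu\int\psi\,d\mu$ decays exponentially whenever $\varphi$ is H\"older and $\psi$ is bounded and measurable. It satisfies the \emph{Central Limit Theorem} if $n^{-1/2}\sum_{j<n}(\varphi\circ f^j-\int\varphi\,d\mu)$ converges in law to a possibly degenerate Gaussian whenever $\varphi$ is H\"older. We can now state the main result.

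\begin{maintheorem}\label{thm:A}
Let $f\in\G$ and $t\in(t^-,t^+)$. Then:
\begin{enumerate}
\item $-t\log|Df|$ has a unique equilibrium state $\mu_t$, and $h(\mu_t)>0$;
\item $p$ is real analytic in a neighbourhood of $t$;
\item if $f$ is topologically mixing, then $\mu_t$ is exponentially mixing and satisfies the Central Limit Theorem.
\end{enumerate}
Moreover $t^-=-\infty$, unless some critical point is eventually mapped to a periodic orbit of exponent $\lambda_M$.
\end{maintheorem}

In particular, the pressure of any transitive $C^\infty$ interval map fails to be analytic at no more than two points.

Following work of Bruin and Keller \cite{BrK}, Pesin and Senti \cite{PS}, and Bruin and Todd \cite{BT}, Iommi and Todd \cite{IT} proved (1) on $(-\infty,t^+)$, and showed that $p$ is $C^1$ there. Their maps satisfy c), and have non-flat critical points with no orbit relations, so Theorem~\ref{thm:A} contains their main theorem. Przytycki and Rivera-Letelier \cite{PRL} obtained analyticity and statistical properties for $C^3$ maps with finitely many non-flat critical points and all cycles hyperbolic repelling. Dobbs and Todd \cite{DT} did so for maps with finitely many branches and non-positive Schwarzian derivative; see also \cite{Ta} for flat $S$-unimodal maps. Thus case c) is essentially known, and the new cases are a) and b). The memoirs \cite{PRL,DT} also treat invariant Cantor sets and discontinuous maps respectively, which we do not.

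For arbitrary critical sets, earlier work is centred on $t=0$. Buzzi \cite{Buz} proved intrinsic ergodicity for transitive $C^\infty$ maps. Burguet \cite{Bur1}, improving on \cite{BR}, proved that a $C^r$ map with $h_{top}(f)>\lambda_M/r$ has a finite non-zero number of ergodic measures of maximal entropy. Recently Delplanque and Li \cite{DL1,DL2} proved continuity of the exponent at these measures and, for $C^\infty$ maps, exponential mixing, also for potentials of small supremum norm. This does not cover $-t\log|Df|$ for any $t\ne0$, since that potential is unbounded. Delplanque \cite{D} constructs absolutely continuous invariant measures when the exponent is large on a set of positive length. To our knowledge, (1)--(3) were not known for general $C^\infty$ maps on any interval of parameters.

In finite smoothness some hypothesis is needed even at $t=0$, by the examples of Ruette \cite{Ru1}. Ours can be read from the graph of $p$. Let $H^-(t)\le H^+(t)$ be the smaller and the larger of the two numbers
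\[p(t)-tD^-p(t),\qquad p(t)-tD^+p(t).\]
These are the extreme heights at which supporting lines of $p$ at $t$ cross the vertical axis.

\begin{maintheorem}\label{thm:B}
Let $f:I\to I$ be a transitive $C^r$ map, $1<r<\infty$. Then conclusions (1)--(3) of Theorem~\ref{thm:A} hold at every $t$ with $H^-(t)>\lambda_M/r$.
\end{maintheorem}

These parameters form an open interval, which contains $0$ as soon as $h_{top}(f)>\lambda_M/r$ (Lemma~\ref{lem:lines}). The constant $1/r$ cannot be lowered, and $C^\infty$ cannot be replaced by $C^r$ in a), even for piecewise monotone maps.

\begin{prop}\label{prop:sharp}
For every $1<r<\infty$ and $\eps\in(0,1)$ there are a mixing piecewise monotone $C^r$ map with $(t^-,t^+)=\R$ and a parameter $t_0$ with $H^-(t_0)>(1-\eps)\lambda_M/r$, at which there are two ergodic equilibrium states and $p$ is not differentiable.
\end{prop}

We also describe what happens at the ends of $(t^-,t^+)$.

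\begin{prop}\label{prop:ends}
Let $f\in\G$. For every $t\in\R$ there is at most one ergodic equilibrium state of positive entropy. If $t\in\{t^-,t^+\}$ is finite, there is one if and only if $p$ is not differentiable at $t$.
\end{prop}

All the positive results come from Theorem~\ref{thm:scheme}. It provides a single inducing scheme, with few branches of each inducing time, to which all ergodic measures of large entropy lift. Several ingredients have antecedents. Our good times are a variant of the hyperbolic times of Alves \cite{A} and the geometric times of Burguet \cite{Bur2}, used on the interval in \cite{D,DL1}. Counting by polynomial approximation goes back to Yomdin \cite{Yom}, and its dependence on the exponent to Downarowicz and Maass \cite{DM}. The lifting argument is close to that of Pinheiro \cite{Pi}. The use of a Sard-type lemma to connect measures comes from Buzzi, Crovisier and Sarig \cite{BCS}, and the passage from a branch count to exponential tails from Dobbs and Todd \cite{DT}.

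Section~\ref{sec:prelim} collects background. In Section~\ref{sec:tame} we isolate the one property of our maps that the proofs use. Section~\ref{sec:good} studies good times, and Section~\ref{sec:schemes} builds the inducing scheme. Its thermodynamics is worked out in Section~\ref{sec:zero}. Theorems~\ref{thm:A} and~\ref{thm:B} are proved in Section~\ref{sec:proofs}, and the two propositions in Section~\ref{sec:phase}.

\section{Preliminaries: interval maps and countable Markov shifts}\label{sec:prelim}

\subsection{Interval maps}
Throughout, $f$ is a transitive $C^{1+}$ map of $I$, and $B(x,\rho)=(x-\rho,x+\rho)$. The following facts can be found in \cite[Chapters 2 and 4]{Ru2}. Periodic points are dense and $h_{top}(f)>0$. Either $f$ is mixing, or it exchanges two intervals $I_1,I_2$ which cover $I$ and meet in one point, and $f^2|_{I_1}$ is mixing. If $f$ is mixing, $J$ is a non-degenerate interval and $y\in(0,1)$, then $y\in f^k(J)$ for all large $k$.

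If $g=f^N$ and $\nu\in\M_g$, then $\bar\nu:=\frac1N\sum_{j<N}f^j_*\nu$ lies in $\M_f$, and
\[h_g(\nu)=Nh(\bar\nu),\qquad \lambda_g(\nu)=N\lambda(\bar\nu).\]
Every ergodic $\mu\in\M_f$ equals $\bar\nu$ for some $g$-ergodic $\nu$. Passing from $f$ to $f^N$ multiplies $p$, $H^\pm$ and $\lambda_M$ by $N$.

We use Ruelle's inequality $h(\mu)\le\max\{\lambda(\mu),0\}$ for ergodic $\mu$ \cite{Rue}. We also use the following consequence of the entropy formulas of Katok and Brin--Katok \cite{Ka,BK}, in which $d_n(x,y)=\max_{0\le j<n}|g^jx-g^jy|$.

\begin{prop}\label{prop:katok}
Let $\nu$ be ergodic for a continuous map $g:I\to I$, and let $c>0$. Suppose that for every $\eps>0$ there is $C_\eps$ such that, for all large $n$, some set of measure at least $c$ is covered by $C_\eps e^{an}$ sets of $d_n$-diameter at most $\eps$. Then $h_g(\nu)\le a$.
\end{prop}

The next two lemmas are standard; compare \cite{Pr,IT}.

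\begin{lema}\label{lem:exp}
We have $\lambda_m\ge0$ and $\lambda_M=\lim_N\frac1N\log\|Df^N\|_\infty>0$. Some ergodic measure has exponent $\lambda_M$.
\end{lema}

\begin{proof}
Suppose $\mu$ is ergodic with $\lambda(\mu)\in[-\infty,0)$. Then $\int\log(|Df|+\eps)\,d\mu<0$ for some $\eps>0$, so $a_n:=\prod_{j<n}(|Df(f^jx)|+\eps)\to0$ for some $x$. By induction and uniform continuity of $Df$, a short enough interval $J\ni x$ has $|f^nJ|\le a_n|J|$ for all $n$. This is impossible, since $J$ contains two periodic points.

The limit exists by subadditivity and is at least $\lambda_M$. Take empirical measures along orbits maximising $|Df^N|$. By upper semicontinuity of $\log|Df|$, any accumulation point has exponent at least the limit. This gives equality, and almost every ergodic component has exponent $\lambda_M$. Finally $\lambda_M\ge h_{top}(f)>0$ by Ruelle's inequality.
\end{proof}

Thus $p$ is finite and convex, with slopes in $[-\lambda_M,-\lambda_m]$.

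\begin{lema}\label{lem:lines}
\begin{enumerate}
\item[(a)] $H^-$ is lower semicontinuous. If the free energies of $\mu_n\in\M_f$ at $t$ tend to $p(t)$, then $\liminf h(\mu_n)\ge H^-(t)$.
\item[(b)] $H^+\le h_{top}(f)=H^-(0)$, and $H^-(t')\ge H^+(t)$ for $t'$ strictly between $0$ and $t$.
\item[(c)] $H^-\ge0$ everywhere, $t^-<0<t^+$, and $H^->0$ on $(t^-,t^+)$.
\end{enumerate}
\end{lema}

\begin{proof}
(a) A limit of supporting lines at $t_n\to t$ is a supporting line at $t$. So is any limit of the lines $s\mapsto h(\mu_n)-s\lambda(\mu_n)$.

(b) The first claim holds because $p(0)=h_{top}(f)$. If $l,l'$ support $p$ at $t,t'$, then $l'-l$ is non-positive at $t$ and non-negative at $t'$, hence non-negative at $0$.

(c) The functions $p(t)+\lambda_mt$ and $p(t)+\lambda_Mt$ are non-negative, and positive at $0$. The first is non-increasing and the second is non-decreasing. Their minimum is at most $H^-(t)$.
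\end{proof}

\subsection{Countable Markov shifts}
Consider a directed graph with finitely many vertices and at most countably many edges. Assume that it is \emph{primitive}: for some $l\ge1$, every ordered pair of vertices is joined by a path of length $l$. Let $(\Sigma,\sigma)$ be the shift on one-sided infinite edge paths. It is finitely primitive in the sense of \cite{MU}.

A function $\Phi:\Sigma\to\R$ is \emph{locally H\"older} if, for some $C>0$ and $\theta<1$, it varies by at most $C\theta^n$ on every cylinder of length $n\ge1$. It is \emph{summable} if $\sum_W\sup_{[W]}e^\Phi<\infty$, the sum being over edges. We write $P^G(\Phi)$ for the Gurevich pressure and $S_n\Phi$ for Birkhoff sums. The next theorem is due to Mauldin and Urba\'nski \cite[Chapter 2]{MU} and Sarig \cite{Sa1,Sa2}.

\begin{teo}\label{thm:cms}
Let $\Phi$ be locally H\"older.
\begin{enumerate}
\item[(i)] $P^G(\Phi)$ is the supremum of $h(m)+\int\Phi\,dm$ over invariant probability measures with $\Phi\in L^1(m)$. It suffices to take measures using finitely many edges. It is finite if and only if $\Phi$ is summable.
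\item[(ii)] If $\Phi$ is summable, there is an invariant Gibbs measure $m_\Phi$: the measure of a cylinder of length $n$ is uniformly comparable to $e^{S_n\Phi-nP^G(\Phi)}$ on that cylinder. It is exact, and the logarithm of its Jacobian is locally H\"older. If $\Phi\in L^1(m_\Phi)$, then $m_\Phi$ is the unique measure attaining the supremum in (i).
\item[(iii)] If $\Phi_1,\Phi_2$ are locally H\"older and $\Phi+\eps(|\Phi_1|+|\Phi_2|)$ is summable for some $\eps>0$, then $P^G(\Phi+u_1\Phi_1+u_2\Phi_2)$ is real analytic near $u=0$. Its partial derivatives at $0$ are $\int\Phi_i\,dm_\Phi$.
\end{enumerate}
\end{teo}

Being exact and fully supported, $m_\Phi$ has positive entropy unless $\Sigma$ is a point.

\section{Tame maps}\label{sec:tame}

Suppose $Df$ is $\alpha$-H\"older, $0<\alpha\le1$, and let $g=f^N$. Extend $g$ to a $C^1$ map of $\R$ which is affine on each side of $I$. For $x\in I$, the \emph{distortion radius} $\omega(x)=\omega_g(x)$ is the largest $\rho\in[0,1]$ such that $Dg\ne0$ on $B(x,\rho)$ and
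\begin{equation}\label{eq:omega}
\left|\log\frac{Dg(y)}{Dg(z)}\right|\le\left(\frac{|y-z|}{\rho}\right)^{\alpha}\qquad\text{for } y,z\in B(x,\rho).
\end{equation}
The function $\omega$ is $1$-Lipschitz. By the chain rule, the $\alpha$-H\"older constant of $Dg$ is at most $A_1^N$ for some $A_1=A_1(f,\alpha)\ge1$. Hence, for $s\in(0,1]$,
\begin{equation}\label{eq:crude}
|Dg(x)|\ge s\quad\Longrightarrow\quad\omega(x)\ge\left(\frac{s}{2A_1^N}\right)^{1/\alpha},
\end{equation}
because $|Dg|\ge s/2$ on the ball of that radius. We call a set $E\subset I$ \emph{$g$-small} if $\diam E\le\inf_E\omega_g$.

\begin{defi}
Let $\kappa>0$. The map $f$ is \emph{$\kappa$-tame} if, for some H\"older exponent $\alpha$ of $Df$, there are $\delta_N>0$ and $C_N\ge1$ with $\frac1N\log C_N\to0$ such that the following holds. For all $N\ge1$, $s\in(0,1]$ and intervals $T\subset I$ with $|T|\le\delta_N$, the set
\[\{x\in T:|Df^N(x)|\ge s\}\]
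is a union of at most $C_Ns^{-\kappa}$ sets which are $f^N$-small. In this case we put
\[h_\kappa:=\frac{\kappa}{1+\kappa}\,\lambda_M.\]
\end{defi}

Tameness passes, with the same $\kappa$, to iterates and to their restrictions to invariant intervals.

\begin{prop}\label{prop:tame}
If $f$ is $C^r$, then it is $\kappa$-tame for every $\kappa>1/(r-1)$. If $f\in\G$, then it is $\kappa$-tame for every $\kappa>0$.
\end{prop}

The proof uses a dyadic covering lemma.

\begin{lema}\label{lem:dyadic}
There is $A_0=A_0(f,\alpha)$ with the following property. Let $E\subset\{x\in I:|Df^N(x)|\ge s\}$, let $Z\subset I$ be finite and non-empty, and let $c,s\in(0,1]$. If $\omega_{f^N}\ge c\dist(\cdot,Z)$ on $E$, then $E$ is a union of at most $A_0c^{-1}\#Z\,(N+\log\frac1s)$ sets which are $f^N$-small.
\end{lema}

\begin{proof}
Let $\rho$ be the lower bound in \eqref{eq:crude}. The points of $E$ within $\rho$ of $Z$ form at most $2\#Z$ small sets. Those whose distance to $Z$ is in $[2^j\rho,2^{j+1}\rho]$ lie in $2\#Z$ intervals of length $2^j\rho$, so they form at most $2\#Z\lceil1/c\rceil$ small sets. Only $0\le j\le\log_2(1/\rho)$ is needed.
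\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tame}]
Let $g=f^N$ and $E=\{x\in T:|Dg(x)|\ge s\}$. In each case we cover $E$ by intervals $J$ and choose a set $Z\subset\overline J$ of bounded cardinality containing $\partial J$. For $x\in E\cap J$ with $\Delta:=\dist(x,Z)>0$, we show that $Dg\neq0$ and
\begin{equation}\label{eq:local}
\left|\log\frac{Dg(y)}{Dg(z)}\right|\le K\left(\frac{|y-z|}{\Delta}\right)^\alpha\qquad\text{on }B(x,c'\Delta),
\end{equation}
with $K$ and $c'\le1/2$ independent of $N,s,T$. Lemma~\ref{lem:dyadic} then applies to $E\cap J$ with $c=\min\{c',K^{-1/\alpha}\}$.

\smallskip\noindent\emph{$C^r$ maps, and case a).} Put $\beta=r-1$, $\alpha=\min\{1,\beta\}$ and $k=\lceil\beta\rceil-1$. By Taylor's theorem there is $K_N>0$ such that, on any interval $J\subset I$, we can write $Dg=q+v$, where $q$ is a polynomial of degree at most $k$ and
\[|v|\le K_N|J|^\beta,\qquad|v(y)-v(z)|\le K_N|J|^\beta\left(\frac{|y-z|}{|J|}\right)^\alpha.\]
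Define $\delta_N$ by $K_N\delta_N^\beta=1/10$. Cut $T$ into $\lceil s^{-1/\beta}\rceil$ equal intervals $J$, so that $K_N|J|^\beta\le s/10$. At $x\in E\cap J$ we have $|q(x)|\ge9s/10$. Let $Z$ consist of $\partial J$ and of those real parts of complex roots of $q$ which lie in $J$. Then $\#Z\le k+2$.

Every root is at distance at least $\Delta$ from $x$, so $|Dq/q|\le2k/\Delta$ on $B(x,\Delta/2)$. Take $c'=1/(4k+4)$. On $B(x,c'\Delta)$ we get $|q(x)|/2\le|q|\le2|q(x)|$, and hence $|Dg|\ge|q(x)|/3$. Since $\Delta\le|J|$, we also get
\[|Dg(y)-Dg(z)|\le\left(4k+\tfrac19\right)|q(x)|\left(\frac{|y-z|}{\Delta}\right)^\alpha.\]
This gives \eqref{eq:local} with $K=12k+1$. So $E$ is a union of $O(s^{-1/\beta}(N+\log\frac1s))$ small sets, which is $O(Ns^{-\kappa})$ for $\kappa>1/\beta$. In case a), $r$ is arbitrary.

\smallskip\noindent\emph{Case b).} Let $\alpha$ be a H\"older exponent for $Df$ and all the functions $w$. Say that $g$ has order $\ell\ge1$ on one side of $\zeta$ if $|Dg(x)|=|x-\zeta|^{\ell-1}e^{w(x)}$ on that side near $\zeta$, with $w$ $\alpha$-H\"older. In that case
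\[|g(x)-g(\zeta)|=|x-\zeta|^\ell\int_0^1u^{\ell-1}e^{w(\zeta+u(x-\zeta))}\,du,\]
and the logarithm of the integral is $\alpha$-H\"older in $x$. As our maps are Lipschitz, it follows that orders multiply under composition. No critical point is periodic, since $\lambda_m\ge0$, so an orbit meets each critical point at most once. Therefore the orders of $f^N$ are bounded by some $\ell_*$ independent of $N$.

By compactness we can choose $\delta_N$ so that every $T$ lies in a neighbourhood of a point $\zeta$, on each side of which the representation holds with $|w(y)-w(z)|\le(|y-z|/\delta_N)^\alpha$. Take $J=T$ and $Z=\partial T\cup(\{\zeta\}\cap T)$. Then \eqref{eq:local} holds with $c'=1/2$ and $K=2\ell_*+1$. So $O(N+\log\frac1s)$ small sets suffice.

\smallskip\noindent\emph{Case c).} The map $g$ has finitely many critical points, and $v=|Dg|^{-1/2}$ is convex between them. For smooth maps this is the composition rule for the Schwarzian derivative. In general, mollify $|Df|^{-1/2}$ locally, integrate, and pass to the $C^1$ limit.

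Choose $\delta_N$ so that $T$ contains at most one critical point of $g$. The values of $v$ on $E$ lie in $O(N+\log\frac1s)$ ranges $[2^j,2^{j+1}]$. For each range, $T\cap\{2^j\le v\le2^{j+1}\}$ consists of at most four intervals $J$. Take $Z=\partial J$. By convexity, $v$ is $2^{j+1}\Delta^{-1}$-Lipschitz on $B(x,\Delta/2)$, which gives \eqref{eq:local} with $c'=1/2$ and $K=4$. So $O((N+\log\frac1s)^2)$ small sets suffice.
\end{proof}

\section{Measures of large entropy have many good times}\label{sec:good}

Fix integers $N\ge1$ and $M\ge2$. Put $g=f^N$ and $\delta=1/M$, and write $x_j=g^j(x)$. We follow along each orbit a scale at which distortion is controlled. For $x\in I$ let $\rho_0(x)=\delta$ and
\[\eta_j(x):=\min\{\rho_j(x),\omega(x_j),\delta\},\qquad\rho_{j+1}(x):=\tfrac16|Dg(x_j)|\,\eta_j(x).\]

\begin{defi}
An integer $n\ge1$ is a \emph{good time} for $x$ if $\rho_n(x)\ge\delta$.
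\end{defi}

By induction, for $n,k\ge1$,
\begin{align}
\rho_n(x)&=\min_{0\le j<n}6^{j-n}|Dg^{n-j}(x_j)|\min\{\omega(x_j),\delta\},\label{eq:rho}\\
\rho_{k+n}(x)&=\min\left\{\rho_n(x_k),\ 6^{-n}|Dg^n(x_k)|\,\rho_k(x)\right\}.\label{eq:cocycle}
\end{align}
In particular, if $k+n$ is good for $x$ then $n$ is good for $x_k$. By \eqref{eq:crude}, $\rho_n(x)>0$ exactly when $Dg^n(x)\ne0$. If $\eta_j=\eta_j(x)>0$, then \eqref{eq:omega} and the inequalities $6/e>2$ and $6e<17$ give
\begin{equation}\label{eq:step}
2\,\frac{\rho_{j+1}}{\eta_j}\le|Dg|\le17\,\frac{\rho_{j+1}}{\eta_j}\qquad\text{on }\overline{B(x_j,\eta_j)}.
\end{equation}

\begin{lema}\label{lem:pull}
If $n$ is good for $x$, then $g^n$ maps an open interval $V\ni x$ of $\R$ diffeomorphically onto $B(x_n,\delta)$. For $y,z\in V$ and $0\le j<n$,
\[|y_j-z_j|\le2^{j-n}\,\frac{\eta_j(x)}{\delta}\,|y_n-z_n|,\qquad
\left|\log\frac{Dg^n(y)}{Dg^n(z)}\right|\le\frac{|y_n-z_n|^\alpha}{\delta^\alpha(2^\alpha-1)}.\]
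\end{lema}

\begin{proof}
By \eqref{eq:step}, $g$ has an inverse branch $B(x_{j+1},\rho_{j+1})\to B(x_j,\eta_j)$ taking $x_{j+1}$ to $x_j$, with Lipschitz constant $\eta_j/(2\rho_{j+1})$. Since $\eta_j\le\rho_j$ and $\delta\le\rho_n$, these branches compose on $B(x_n,\delta)$ and give the first estimate. The second follows by summing \eqref{eq:omega}, as $\eta_j\le\omega(x_j)$.
\end{proof}

Let $\hat g$ be the shift on the space of full orbits $\hat x=(x_j)_{j\in\mathbb Z}$ in $I$, and let $\hat\nu$ be the natural extension of $\nu\in\M_g$. Define
\[G:=\{\hat x: n\text{ is good for }x_{-n}\text{ for every }n\ge1\}.\]

\emph{For the rest of this section, $f$ is $\kappa$-tame and $\delta\le\delta_N$.} Let $L=\|Dg\|_\infty>1$ and
\begin{equation}\label{eq:ab}
a:=\frac{\kappa}{1+\kappa}\log L,\qquad b:=a+\log\left(34\,C_Ne^{\kappa+1}(1+\log L)\right).
\end{equation}
Then $\kappa(\log L-a)=a$ and $b>a+\log6$. By Lemma~\ref{lem:exp}, $b/N\to h_\kappa$ as $N\to\infty$.

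\begin{lema}\label{lem:count}
Let $E_{n,k}$ be the set of $x\in I$ which satisfy $|Dg^n(x)|\ge e^{an}$ and have at most $k$ good times in $\{1,\dots,n-1\}$. Then $E_{n,k}$ is a union of at most $M^{k+1}e^{bn}$ sets $A$ such that
\begin{equation}\label{eq:A}
\diam g^j(A)\le\inf_A\eta_j\qquad\text{for }0\le j<n.
\end{equation}
\end{lema}

\begin{proof}
For $x\in E_{n,k}$ put $s_j=\lfloor\log(L/|Dg(x_j)|)\rfloor\ge0$. Then $\sum_{j<n}s_j\le n(\log L-a)$. The number of possible sequences $(s_j)_{j<n}$ is at most
\[\binom{n+\lfloor n\log L\rfloor}{n}\le\big(e(1+\log L)\big)^n,\]
and there are at most $2^n$ possible sets of good times in $\{1,\dots,n-1\}$. Fix both pieces of data. We subdivide the corresponding set of points successively for $j=0,\dots,n-1$. Let $A$ be a piece satisfying \eqref{eq:A} at all times before $j$.

If $j=0$ or $j$ is good, then $\rho_j\ge\delta$ on $A$, and we cut $A$ into $M$ parts whose $g^j$-images have diameter at most $\delta$. Otherwise $\rho_j<\delta$ on $A$. In this case \eqref{eq:A} and \eqref{eq:step} at time $j-1$ give $\diam g^j(A)\le17\rho_j(x)$ for every $x\in A$, and we cut $A$ into $17$ parts whose images have diameter at most $\inf_A\rho_j$.

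In both cases, the image of each part lies in an interval of length at most $\delta_N$, and $|Dg|\ge e^{-s_j-1}$ on that image. By tameness we can cut each part into at most $C_Ne^{\kappa(s_j+1)}$ pieces with $g$-small images. These satisfy \eqref{eq:A} at time $j$.

For fixed data, the final number of pieces is at most
\[M^{k+1}(17C_Ne^\kappa)^ne^{\kappa\sum s_j}\le M^{k+1}(17C_Ne^\kappa)^ne^{an}.\]
Multiplying by the number of choices of data gives $M^{k+1}e^{bn}$.
\end{proof}

\begin{lema}\label{lem:freq}
If $\nu$ is $g$-ergodic and $h_g(\nu)>b$, then $\hat\nu(G)\ge(h_g(\nu)-b)/\log M$.
\end{lema}

\begin{proof}
The sets $G_i=\{\hat x:i\text{ is good for }x_{-i}\}$ decrease to $G$. Given $\gamma>\hat\nu(G)$, choose $i$ with $\hat\nu(G_i)<\gamma$. If $j\ge i$ is good for $x_0$, then $\hat g^j\hat x\in G_i$. Also $\lambda_g(\nu)>a$ by Ruelle's inequality. The Ergodic Theorem therefore gives $\nu(E_{n,\lfloor\gamma n\rfloor})\to1$.

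Let $x,y$ belong to a set $A$ of Lemma~\ref{lem:count}. By \eqref{eq:A} and \eqref{eq:step}, the ratios $|x_j-y_j|/\eta_j(x)$, $0\le j<n$, are at most $1$ and at least double at each step. So $|x_j-y_j|\le2^{j+1-n}$, and $A$ has $d_{n-l}$-diameter at most $2^{-l}$ for each $l<n$. Proposition~\ref{prop:katok} gives $h_g(\nu)\le b+\gamma\log M$.
\end{proof}

The critical values may form an uncountable set. The next lemma shows that measures of large entropy do not see it.

\begin{lema}\label{lem:sard}
If $\nu$ is $g$-ergodic and $h_g(\nu)>a$, then for every $k\ge1$ the set $Y_k$ of critical values of $g^k|_I$ has $\nu(Y_k)=0$.
\end{lema}

\begin{proof}
Apply tameness to the iterate $f^{Nk}$. For $s\in(0,1]$, the set $\{x\in I:|Dg^k(x)|\ge s\}$ is a union of at most $Cs^{-\kappa}$ sets which are $g^k$-small, with $C$ independent of $s$. Their convex hulls contain no critical point of $g^k$. Removing these hulls from $I$ leaves at most $Cs^{-\kappa}+1$ intervals, which contain all the critical points and on which $|Dg^k|<s$. Their images have total length at most $s$. So $Y_k$ is covered by $(C+2)s^{-\kappa}$ intervals of length $s^{1+\kappa}$.

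Taking $s^{1+\kappa}=\eps L^{-n}$, we cover $Y_k$ by $C_\eps e^{an}$ sets of $d_n$-diameter at most $\eps$. If $\nu(Y_k)>0$, Proposition~\ref{prop:katok} would give $h_g(\nu)\le a$.
\end{proof}

\section{Inducing schemes}\label{sec:schemes}

\begin{defi}\label{def:scheme}
An \emph{inducing scheme} consists of a finite family $\cP$ of disjoint open subintervals of $I$, an at most countable family $\cW$ of disjoint open intervals, each contained in a member of $\cP$, and a function $\tau:\cW\to\N$, with the following properties.
\begin{itemize}
\item For $W\in\cW$, the map $F=f^{\tau(W)}$ takes $\overline W$ diffeomorphically onto the closure of a member of $\cP$, and $|DF|\ge2$.
\item There are $K,\alpha>0$ such that, for $W\in\cW$, $y,z\in\overline W$ and $0\le j\le\tau(W)$,
\[|f^jy-f^jz|\le K|Fy-Fz|,\qquad\left|\log\frac{DF(y)}{DF(z)}\right|\le K|Fy-Fz|^\alpha.\]
\item The graph with vertex set $\cP$, in which $W$ is an edge from the interval containing it to $F(W)$, is primitive.
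\end{itemize}
\end{defi}

Let $\Sigma$ be the path space of this graph. For $\xi=(W_i)_i\in\Sigma$, the closures of the intervals $\bigcap_{i<n}F^{-i}W_i$ shrink to a point $\pi(\xi)$. Different words of the same length give disjoint open intervals, so $\pi$ is at most two-to-one. We regard $\tau$ and $\log|DF|$ as functions on $\Sigma$, using the branch $W_0$. Both are locally H\"older, and
\begin{equation}\label{eq:DFtau}
0<\log|DF|\le\tau\log\|Df\|_\infty.
\end{equation}
An invariant probability measure $m$ on $\Sigma$ with $\int\tau\,dm<\infty$ \emph{projects} to the measure $\mu\in\M_f$ given by
\[\int\varphi\,d\mu=\frac{1}{\int\tau\,dm}\int\sum_{j<\tau}\varphi\circ f^j\circ\pi\,dm.\]
We then call $\mu$ \emph{compatible} with the scheme, and $m$ a \emph{lift} of $\mu$. The factor map $(\xi,j)\mapsto f^j(\pi\xi)$, from the tower of height $\tau$ to $I$, is countable-to-one and so preserves entropy. Abramov's formula (see also \cite{Z}) gives $h(m)=h(\mu)\int\tau\,dm$. Hence the \emph{induced potential} $\Psi_t:=-t\log|DF|-p(t)\tau$ satisfies
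\begin{equation}\label{eq:abramov}
h(m)+\int\Psi_t\,dm=\big(h(\mu)-t\lambda(\mu)-p(t)\big)\int\tau\,dm.
\end{equation}

\begin{teo}\label{thm:scheme}
Let $f$ be mixing and $\kappa$-tame, and let $h_\kappa<h_1<h_{top}(f)$. There are an inducing scheme and constants $h_0<h_1$ and $C,\Theta>0$ such that:
\begin{enumerate}
\item[a)] $\#\{W\in\cW:\tau(W)=n\}\le Ce^{h_0n}$ for all $n$;
\item[b)] every ergodic $\mu\in\M_f$ with $h(\mu)>h_1$ has a lift $m$ with $\int\tau\,dm\le\Theta$.
\end{enumerate}
\end{teo}

We first describe the construction, for arbitrary $g=f^N$ and $\delta=1/M$ as at the start of Section~\ref{sec:good}. Choose a finite union $Q\subset I$ of periodic orbits such that every component of $I\setminus Q$ is shorter than $\delta$. Let $\cP_0$ be the family of bounded components of $\R\setminus Q$, and let $X$ be their union.

Suppose that $x\in X$, that $n$ is good for $x$, and that $x_n\notin Q$. Let $U$ be the component of $B(x_n,\delta)\setminus Q$ containing $x_n$, and let $W\ni x$ be its pull-back given by Lemma~\ref{lem:pull}. Since $g(Q)\subset Q$, the interval $W$ misses $Q$, so it lies in a member of $\cP_0$. Hence $U=g^n(W)\subset I$. This forces $x_n\in X$, since otherwise $U$ would reach beyond an endpoint of $I$. Thus $U\in\cP_0$ and $\overline U\subset B(x_n,\delta)$. We call $(W,n)$ a \emph{good pair}.

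Such a $W$ is a component of $\R\setminus g^{-n}(Q)$. So if two good pairs $(W,n)$ and $(W',n')$ with $n'\le n$ intersect, then $W\subset W'$. Keep only those good pairs $(W,n)$ which meet no good pair with $n'<n$. Their intervals form a disjoint family $\cW_0$, and on each we put $\tau_0=n$ and $F_0=g^n$. Let $\Gamma_0$ be the graph with vertices $\cP_0$ and edges $\cW_0$.

If $x$ and $n$ are as above, then $\tau_0(x)\le n$. If the inequality is strict, then $n-\tau_0(x)$ is good for $F_0(x)\in X$. By induction,
\begin{equation}\label{eq:sync}
x\in X,\ n\text{ good for }x,\ x_n\notin Q\quad\Longrightarrow\quad n=\sum_{i<k}\tau_0(F_0^ix)\ \text{ for some }k\ge1.
\end{equation}

Let $\cC$ be a strongly connected component of $\Gamma_0$ containing an edge. Let $d$ be its period and $\cP$ one of its cyclic classes of vertices. By Lemma~\ref{lem:pull}, the paths of length $d$ in $\cC$ starting in $\cP$ define an inducing scheme, with
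\[F=F_0^d,\qquad\tau=N\sum_{i<d}\tau_0\circ F_0^i.\]
We call it \emph{the scheme of $\cC$}.

\begin{lema}\label{lem:lift}
Let $\nu$ be $g$-ergodic and non-atomic, with $\hat\nu(G)>0$. There is a component $\cC(\nu)$ such that $x_0$ lies in a vertex of $\cC(\nu)$ for almost every $\hat x\in G$. Moreover, $\bar\nu$ has a lift $m$ to the scheme of $\cC(\nu)$ with $\int\tau\,dm\le Nd/\hat\nu(G)$.
\end{lema}

\begin{proof}
Almost every orbit avoids $Q\cup\partial I$. For almost every $\hat x\in G$, recurrence provides $n\ge1$ with $B(x_{-n},2^{-n}\delta)\subset I$. Then $B(x_0,\delta)\subset I$ by Lemma~\ref{lem:pull}, so $x_0\in X$.

The first return time $R(\hat x)$ to $G$ is good for $x_0$. By \eqref{eq:sync}, it corresponds to some number $k(\hat x)\in[1,R(\hat x)]$ of steps of $F_0$. Define
\[\tilde\nu(B):=\int_G\sum_{i<k(\hat x)}\mathbf 1_B(F_0^ix_0)\,d\hat\nu(\hat x).\]
The return map preserves $\hat\nu|_G$, so $\tilde\nu$ is $F_0$-invariant. By Kac's formula, its mass lies in $[\hat\nu(G),1]$ and, for bounded measurable $\varphi$,
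\begin{equation}\label{eq:kac}
\int\sum_{j<\tau_0}\varphi\circ g^j\,d\tilde\nu=\int_G\sum_{j<R(\hat x)}\varphi(x_j)\,d\hat\nu=\int\varphi\,d\nu.
\end{equation}
The return map is ergodic. So for almost every $\hat x\in G$, the $F_0$-orbit of $x_0$ visits each vertex of positive $\tilde\nu$-measure infinitely often. These vertices therefore lie in one component $\cC(\nu)$.

The restriction of $\tilde\nu$ to the chosen cyclic class is $F$-invariant and has mass at least $\hat\nu(G)/d$. Its images under $F_0^i$, $0\le i<d$, add up to $\tilde\nu$. Normalise it and transport it to $\Sigma$ by itineraries, obtaining $m$. Applying \eqref{eq:kac} to $\sum_{i<N}\varphi\circ f^i$ shows that $m$ projects to $\bar\nu$, and $\varphi=1$ gives the bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scheme}]
Choose $N$ so that $b<Nh_1$ in \eqref{eq:ab}. Then choose $\delta=1/M\le\delta_N$, and perform the construction above.

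\smallskip\noindent\emph{Counting the branches.} For each $W\in\cW_0$ with $\tau_0(W)=n$, pick $x^W\in W$ for which $n$ is good. By the definition of $\cW_0$, this point has no earlier good time. If $|Dg^n(x^W)|<e^{an}$, then bounded distortion gives $|W|\ge ce^{-an}$, with $c>0$ independent of $W$ and $n$. There are at most $e^{an}/c$ such intervals, since they are disjoint.

For the other intervals, $x^W\in E_{n,0}$. Suppose that $x=x^W$ and $x'=x^{W'}$ lie in the same set $A$ of Lemma~\ref{lem:count}, and that $g^nW=g^nW'$. For $j<n$, Lemma~\ref{lem:pull} gives
\[g^jW\subset B(x_j,\omega(x_j)),\qquad g^jW'\subset B(x_j',\omega(x_j')).\]
These two balls overlap by \eqref{eq:A} and contain no critical point, so $g$ is injective on their union. Descending induction on $j$ gives $W=W'$. Hence
\begin{equation}\label{eq:branches}
\#\{W\in\cW_0:\tau_0(W)=n\}\le c^{-1}e^{an}+\#\cP_0\,Me^{bn}\le C'e^{bn}.
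\end{equation}

\smallskip\noindent\emph{All measures of large entropy use the same component.} Let $\nu$ be $g$-ergodic with $h_g(\nu)>Nh_1$. Such measures exist because $h_1<h_{top}(f)$. They are non-atomic, and Lemma~\ref{lem:freq} gives
\begin{equation}\label{eq:Gmass}
\hat\nu(G)\ge(Nh_1-b)/\log M>0.
\end{equation}
Choose a vertex $P'$ of $\cC(\nu)$ such that $G'=G\cap\{x_0\in P'\}$ has positive measure. We have $\lambda_g(\nu)>b>\log6$. By this and Lemma~\ref{lem:sard}, almost every $\hat y$ has the following properties:
\begin{itemize}
\item $y_0\in(0,1)$, and $y_0$ is not a critical value of any iterate of $g|_I$;
\item $6^{-n}|Dg^n(y_0)|\to\infty$;
\item $\hat g^n\hat y\in G'$ for infinitely many $n>0$.
\end{itemize}
Let $P\in\cP_0$ be arbitrary. By mixing, there are $x\in P$ and $k\ge1$ with $x_k=y_0$. Then $Dg^k(x)\ne0$, so $\rho_k(x)>0$. If $n$ is large and $\hat g^n\hat y\in G'$, then $k+n$ is good for $x$ by \eqref{eq:cocycle}, and $x_{k+n}\in P'$. By \eqref{eq:sync}, there is a path from $P$ to $P'$.

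Thus $\cC(\nu)$ can be reached from every vertex. At most one component has this property, so $\cC=\cC(\nu)$ does not depend on $\nu$.

\smallskip\noindent\emph{Conclusion.} Take the scheme of $\cC$. Part b) follows from Lemma~\ref{lem:lift} and \eqref{eq:Gmass}. The values of $\tau$ are multiples of $N$, and by \eqref{eq:branches} at most $(C'n)^de^{bn}$ branches have $\tau=Nn$. This gives a) for any $h_0\in(b/N,h_1)$.
\end{proof}

\section{The induced potential has zero pressure and exponential tails}\label{sec:zero}

The first result here applies to any inducing scheme. It plays the role of \cite[Sections 4 and 5]{IT}.

\begin{prop}\label{prop:gibbs}
Let $t\in\R$. Suppose that there are measures $\mu_n\in\M_f$ whose free energies at $t$ tend to $p(t)$, with lifts $m_n$ to a given scheme satisfying $\int\tau\,dm_n\le\Theta<\infty$. Then $P^G(\Psi_t)=0$, and the Gibbs measure $m_t$ of $\Psi_t$ projects to an ergodic equilibrium state $\mu_t$. No other equilibrium state is compatible with the scheme. If $\Sigma$ is not a point, then $h(\mu_t)>0$.
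\end{prop}

\begin{proof}
The right side of \eqref{eq:abramov} is never positive. Applying this to measures using finitely many edges gives $P^G(\Psi_t)\le0$. Along $m_n$ it tends to $0$, so $P^G(\Psi_t)=0$. In particular $\Psi_t$ is summable and $m_t$ exists.

Let $\tau_k=\min\{\tau,k\}$ for $k\ge1$. Testing with the measures $m_n$ gives $P^G(\Psi_t-u\tau_k)\ge-u\Theta$ for $u>0$. Differentiating at $u=0$, by Theorem~\ref{thm:cms}(iii), we get $\int\tau_k\,dm_t\le\Theta$. Hence $\int\tau\,dm_t\le\Theta$, and $\Psi_t\in L^1(m_t)$ by \eqref{eq:DFtau}.

So $m_t$ is the unique measure with integrable $\tau$ for which \eqref{eq:abramov} vanishes. Its projection is therefore the unique compatible equilibrium state. Ergodicity and positivity of entropy pass from $m_t$ to $\mu_t$.
\end{proof}

\begin{prop}\label{prop:tails}
Take the scheme of Theorem~\ref{thm:scheme}, and suppose that $H^-(t)>h_1$. Then $\Psi_t+\eps\tau$ is summable for some $\eps>0$.
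\end{prop}

\begin{proof}
By Lemma~\ref{lem:lines}(a), there is $\eps>0$ such that
\begin{equation}\label{eq:gap}
\mu\in\M_f,\ h(\mu)\le h_1\quad\Longrightarrow\quad h(\mu)-t\lambda(\mu)\le p(t)-2\eps.
\end{equation}
Fix vertices $P,P'$ and a path $\gamma$ from $P'$ to $P$, with $l$ edges and total inducing time $n_0$. Let $\cW(n)$ be the finite set of edges from $P$ to $P'$ with $\tau=n$, and suppose it is non-empty. Put
\[z_W=\sup_{[W]}e^{\Psi_t},\qquad Z_n=\sum_{W\in\cW(n)}z_W.\]
Concatenate loops $W\gamma$, chosen independently with probabilities $z_W/Z_n$, and average the resulting measure over $l+1$ shifts. This gives an invariant measure $m$ with
\[(l+1)\int\tau\,dm=n+n_0,\qquad(l+1)h(m)=-\sum_W\frac{z_W}{Z_n}\log\frac{z_W}{Z_n}\le\log\#\cW(n).\]
Since $\Psi_t$ is locally H\"older, there is $C''$ independent of $n$ with
\[(l+1)\left(h(m)+\int\Psi_t\,dm\right)\ge\log Z_n-C''.\]
By Theorem~\ref{thm:scheme}~a), the projection of $m$ has entropy at most $h_1$ once $n$ is large. Then \eqref{eq:abramov} and \eqref{eq:gap} give $\log Z_n\le C''-2\eps n$. So $\sum_ne^{\eps n}Z_n<\infty$, and there are only finitely many pairs $P,P'$.
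\end{proof}

\section{Proofs of Theorems~\ref{thm:A} and~\ref{thm:B}}\label{sec:proofs}

\begin{rem}\label{rem:mixing}
If $f$ is not mixing, then $\nu\mapsto\frac12(\nu+f_*\nu)$ is a bijection from the invariant probability measures of the mixing map $f^2|_{I_1}$ onto $\M_f$. It preserves ergodicity and halves entropies and exponents. Tameness is inherited by $f^2|_{I_1}$. So in this section, and in the proof of Proposition~\ref{prop:ends}, we may assume that $f$ is mixing.
\end{rem}

\begin{prop}\label{prop:main}
If $f$ is $\kappa$-tame and $H^-(t)>h_\kappa$, then conclusions (1)--(3) of Theorem~\ref{thm:A} hold at $t$.
\end{prop}

\begin{proof}
Choose $h_1\in(h_\kappa,H^-(t))$. Then $h_1<h_{top}(f)$, and we take the scheme of Theorem~\ref{thm:scheme}.

\smallskip\noindent\emph{Existence and uniqueness.} By ergodic decomposition, there are ergodic measures whose free energies tend to $p(t)$. By Lemma~\ref{lem:lines}(a), their entropies eventually exceed $h_1$. So Theorem~\ref{thm:scheme}~b) and Proposition~\ref{prop:gibbs} give an equilibrium state $\mu_t$. Almost every ergodic component of an equilibrium state is an equilibrium state. It has entropy at least $H^-(t)>h_1$, so it is compatible with the scheme and equals $\mu_t$. This proves (1).

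\smallskip\noindent\emph{Analyticity.} Let $\Pi(t',s)=P^G(-t'\log|DF|-s\tau)$. By Proposition~\ref{prop:tails}, \eqref{eq:DFtau} and Theorem~\ref{thm:cms}(iii), $\Pi$ is real analytic near $(t,p(t))$, and $\partial_s\Pi=-\int\tau\,dm_t\ne0$ at that point. For $t'$ near $t$ we still have $H^-(t')>h_1$. The previous paragraph then applies with the same scheme, and gives $\Pi(t',p(t'))=0$. As $p$ is continuous, (2) follows from the Implicit Function Theorem.

\smallskip\noindent\emph{Statistical properties.} We use the following theorem of Young \cite[Theorems 3 and 4]{You}. Consider a tower over a full-branched map whose Jacobian has locally H\"older logarithm. If the heights have an exponential tail and greatest common divisor $1$, then observables which are H\"older with respect to the separation time have exponentially decaying correlations against bounded observables, and satisfy the Central Limit Theorem.

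Fix a vertex $P$ and let $\Sigma_P$ be the set of paths starting at $P$. The first return map of $\sigma$ to $\Sigma_P$ is full-branched, and its Jacobian for $m_t$ is as required, by Theorem~\ref{thm:cms}(ii). Let $R$ be the sum of $\tau$ along the first return loop. By primitivity and the Gibbs property there are $l$ and $c>0$ such that, conditionally on any cylinder of length $k$, the path is at $P$ at time $k+l$ with probability at least $c$. So the probability of no return in $k$ steps is at most $C_1\theta^k$, with $\theta<1$. The Gibbs property and Proposition~\ref{prop:tails} also give $\int e^{\eps S_k\tau}\,dm_t\le C_2^k$. Therefore
\[m_t(\Sigma_P\cap\{R>n\})\le C_1\theta^k+C_2^ke^{-\eps n}.\]
Taking $k$ to be a small multiple of $n$ shows that $R$ has an exponential tail.

Let $q$ be the greatest common divisor of the values of $R$. Young's theorem applies to the tower of height $R/q$. The map $(\xi,j)\mapsto f^{qj}(\pi\xi)$ semiconjugates this tower to $f^q$. It sends the invariant measure to some $\nu\in\M_{f^q}$ with $\frac1q\sum_{i<q}f^i_*\nu=\mu_t$, so $\nu\ll\mu_t$. By (1) applied to the mixing map $f^q$, the measure $\mu_t$ is the unique equilibrium state for $f^q$, and is thus $f^q$-ergodic. Hence $\nu=\mu_t$.

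By Definition~\ref{def:scheme}, two points on the same level of the tower which share their first $s\ge1$ loops have images at distance at most $K2^{1-s}$. So H\"older functions on $I$ lift to admissible observables, and (3) holds for $f^q$. To pass to $f$, apply the decay of correlations to $\psi\circ f^i$, $0\le i<q$, and the Central Limit Theorem to $\sum_{i<q}\varphi\circ f^i$.
\end{proof}

It remains to study $t^-$. The strategy is that of \cite[Section 7]{IT}; for rational maps see \cite{MS}.

\begin{prop}\label{prop:tminus}
Let $f$ be a transitive $C^{1+}$ map with $t^->-\infty$. Then every ergodic $\mu$ with $\lambda(\mu)=\lambda_M$ is carried by a periodic orbit to which some critical point is eventually mapped.
\end{prop}

\begin{proof}
Fix $t<t^-$. Then $p(t)=-t\lambda_M$, so $\mu$ is an equilibrium state and $h(\mu)=0$. By Proposition~\ref{prop:gibbs}, applied to a constant sequence, $\mu$ cannot be compatible with a scheme for which $\Sigma$ has more than one point. We construct such a scheme whenever the conclusion fails.

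Suppose first that $\mu$ is non-atomic. Take $g=f^N$ with $N\lambda_M>\log6$, and a $g$-ergodic $\nu$ with $\bar\nu=\mu$. For almost every $\hat x$, the numbers $u_n(\hat x)=6^{-n}|Dg^n(x_{-n})|$, $n\ge0$, are positive and grow exponentially. If their minimum is attained at $n_0$, then $\hat g^{-n_0}\hat x$ belongs to $G_*=\{u_n\ge1\text{ for all }n\}$. Hence $\hat\nu(G_*)>0$. By \eqref{eq:crude}, $\log\omega\in L^1(\nu)$, so $\frac1n\log\omega(x_{-n})\to0$ and
\[\zeta(\hat x):=\inf_{n\ge1}u_n(\hat x)\,\omega(x_{-n})>0\qquad\text{almost everywhere.}\]
By \eqref{eq:rho}, $G=G_*\cap\{\zeta\ge\delta\}$, which has positive measure for small $\delta$. Lemma~\ref{lem:lift} gives a scheme compatible with $\mu$. Its path space is not a point, since $\mu$ is non-atomic.

Now suppose that $\mu$ is carried by the orbit of a periodic point $z$, and that no critical point is eventually mapped to $z$. Take an iterate $g$ with $g(z)=z$ and $Dg(z)>1$. We claim that $z\in(0,1)$. If, say, $z=0$, then $z$ has no interior preimage, because such a point would be critical. Also $g(1)\ne0$, since otherwise any preimage of $1$ would be interior, hence critical. So $g^{-1}(0)=\{0\}$, and $[\eps,1]$ is $g$-invariant for small $\eps$. This contradicts mixing.

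Choose a closed interval $U\subset I$ around $z$ on which $Dg>1$, and let $\phi:U\to U$ be the inverse branch fixing $z$. By mixing, $g^k(y)=z$ for some $k$ and some $y\ne z$ in the interior of $U$. Since $Dg^k(y)\ne0$, there is a local inverse $\psi$ of $g^k$ with $\psi(z)=y$. For large $n$, the inverse branches $\phi^{n+k}$ and $\psi\circ\phi^n$ of $g^{n+k}$ contract by a factor of at least $2$, and map $U$ to disjoint subintervals of $U$. They define a scheme with one vertex and two edges which is compatible with $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
For $t\in(t^-,t^+)$ we have $H^-(t)>0$, by Lemma~\ref{lem:lines}(c). By Proposition~\ref{prop:tame}, $f$ is $\kappa$-tame for some $\kappa$ with $h_\kappa<H^-(t)$, so Proposition~\ref{prop:main} gives (1)--(3). The last assertion follows from Lemma~\ref{lem:exp} and Proposition~\ref{prop:tminus}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
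As $\kappa$ decreases to $1/(r-1)$, the number $h_\kappa$ decreases to $\lambda_M/r$. Apply Propositions~\ref{prop:tame} and~\ref{prop:main}.
\end{proof}

\section{Phase transitions}\label{sec:phase}

We begin with the endpoints, adapting an argument from \cite[Section 9]{IT}.

\begin{proof}[Proof of Proposition~\ref{prop:ends}]
Given two ergodic equilibrium states of positive entropy, choose $\kappa$ and $h_1>h_\kappa$ with $h_1$ below both entropies. Both measures are compatible with the scheme of Theorem~\ref{thm:scheme}, so they coincide by Proposition~\ref{prop:gibbs}.

Let $t\in\{t^-,t^+\}$ be finite. Then $t\ne0$, and one supporting line at $t$ passes through the origin. So $H^-(t)=0$, and $p$ fails to be differentiable at $t$ exactly when $H^+(t)>0$. Any equilibrium state $\mu$ defines a supporting line, so $h(\mu)\le H^+(t)$. This proves one implication.

Conversely, suppose $H^+(t)>0$, and let $t'\to t$ with $t'$ strictly between $0$ and $t$. The ergodic measures $\mu_{t'}$ have entropy at least $H^+(t)$, by Lemma~\ref{lem:lines}. Their free energies at $t$ are $p(t')+(t'-t)\lambda(\mu_{t'})$, which tend to $p(t)$. Apply Theorem~\ref{thm:scheme} with $h_\kappa<h_1<H^+(t)$, and then Proposition~\ref{prop:gibbs}.
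\end{proof}

A Chebyshev polynomial is conjugate to a piecewise affine map by a change of coordinates which is singular on a finite invariant set, and this causes a phase transition at a negative parameter. To obtain a transition inside $(t^-,t^+)$, we make the change of coordinates singular on a horseshoe.

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Choose a non-integer $\beta>r-1$ close to $r-1$, and then a large odd integer $B\ge5$, so that
\begin{equation}\label{eq:B}
\log(B-2)>(1-\eps)\,\frac{1+\beta}{r}\,\log B.
\end{equation}
Let $S:I\to I$ be the continuous map fixing $0$ and $1$ with $B$ full affine laps of slope $\pm B$. Let $\Lambda_0$ be the set of points whose orbits stay in $[1/B,1-1/B]$, and let $\Lambda=\Lambda_0\cup\{0,1\}$. Then $\Lambda_0$ is a Cantor set on which $S$ is conjugate to the full shift on $B-2$ symbols.

The set $S^{-1}\Lambda\setminus\Lambda$ consists of the turning points and of the preimages of $\Lambda_0$ in the two outer laps, so it is compact. Write $\Delta=\dist(\cdot,\Lambda)$. Then $\Delta\circ S=B\dist(\cdot,S^{-1}\Lambda)$. So for small $\gamma>0$, on $\{\Delta\le2\gamma\}$ the map $S$ is locally affine and $\Delta\circ S=B\Delta$.

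Let $\chi:I\to[0,1]$ be a $C^\infty$ function equal to $1$ on $\{\Delta\le\gamma\}$ and supported in $\{\Delta<2\gamma\}$. For $x\notin\Lambda$ define a smoothed escape time by
\[n(x):=\sum_{k\ge0}\prod_{j=0}^k\chi(S^jx).\]
The sum is locally finite, and $n$ is $C^\infty$ on $I\setminus\Lambda$. Put $\psi=B^{-\beta n}$ off $\Lambda$ and $\psi=0$ on $\Lambda$. Then
\begin{equation}\label{eq:self}
\psi\circ S=B^\beta\psi\qquad\text{on }\{\Delta\le\gamma\}.
\end{equation}
Iterating \eqref{eq:self} until the orbit enters the compact set $\{\Delta\ge\gamma\}$ gives $|D^k\psi|=O(\Delta^{\beta-k})$ off $\Lambda$, for every $k\ge0$. So the function $u=DS\cdot\psi\circ S$, taken to be $0$ on $S^{-1}\Lambda$, satisfies
\[|D^ku|=O\big(\dist(\cdot,S^{-1}\Lambda)^{\beta-k}\big)\]
off that set. Consequently $u$ has $\lfloor\beta\rfloor$ derivatives, the last of which is $(\beta-\lfloor\beta\rfloor)$-H\"older.

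Define the homeomorphism $\phi(x)=\int_0^x\psi\big/\int_0^1\psi$, and let $f=\phi\circ S\circ\phi^{-1}$. This map is mixing and piecewise monotone. The derivative of $\phi\circ S$ is a constant multiple of $u$, and $\phi^{-1}$ is $C^\infty$ off $\phi(\Lambda)$, so $f$ is locally $C^{1+\beta}$ there. Near $\phi(\Lambda)$, \eqref{eq:self} shows that $f$ is locally affine with slope $\pm B^{1+\beta}$. Hence $f$ is $C^{1+\beta}$, and in particular $C^r$.

An ergodic measure carried by $\phi(\Lambda)$ has exponent $(1+\beta)\log B$. For any other ergodic measure, almost every point $\phi(x)$ satisfies $|Df^k(\phi(x))|=B^k\psi(S^kx)/\psi(x)$ for all $k$, so by recurrence the exponent is $\log B$. The largest entropies in these two families are $\log(B-2)$ and $\log B$, and both are attained. Therefore $\lambda_m=\log B$, $\lambda_M=(1+\beta)\log B$, and
\[p(t)=\max\big\{\log B-t\lambda_m,\ \log(B-2)-t\lambda_M\big\}.\]
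Thus $(t^-,t^+)=\R$. The two lines cross at
\[t_0=-\frac{\log B-\log(B-2)}{\beta\log B}.\]
At $t_0$ the pressure is not differentiable and there are two ergodic equilibrium states. Finally $H^-(t_0)=\log(B-2)>(1-\eps)\lambda_M/r$ by \eqref{eq:B}.
\end{proof}

\begin{thebibliography}{BCS}

\bibitem[A]{A} J.~F. Alves, \emph{SRB measures for non-hyperbolic systems with multidimensional expansion}, Ann. Sci. \'Ec. Norm. Sup\'er. 33 (2000).

\bibitem[BK]{BK} M. Brin, A. Katok, \emph{On local entropy}, in: Geometric Dynamics, Lecture Notes in Math. 1007, Springer, 1983.

\bibitem[BrK]{BrK} H. Bruin, G. Keller, \emph{Equilibrium states for $S$-unimodal maps}, Ergodic Theory Dynam. Systems 18 (1998).

\bibitem[BT]{BT} H. Bruin, M. Todd, \emph{Equilibrium states for interval maps: the potential $-t\log|Df|$}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem[Bur1]{Bur1} D. Burguet, \emph{Existence of measures of maximal entropy for $C^r$ interval maps}, Proc. Amer. Math. Soc. 142 (2014).

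\bibitem[Bur2]{Bur2} D. Burguet, \emph{SRB measures for $C^\infty$ surface diffeomorphisms}, Invent. Math. 235 (2024).

\bibitem[Buz]{Buz} J. Buzzi, \emph{Intrinsic ergodicity of smooth interval maps}, Israel J. Math. 100 (1997).

\bibitem[BCS]{BCS} J. Buzzi, S. Crovisier, O. Sarig, \emph{Measures of maximal entropy for surface diffeomorphisms}, Ann. of Math. 195 (2022).

\bibitem[BR]{BR} J. Buzzi, S. Ruette, \emph{Large entropy implies existence of a maximal entropy measure for interval maps}, Discrete Contin. Dyn. Syst. 14 (2006).

\bibitem[D]{D} A. Delplanque, \emph{Hyperbolic absolutely continuous invariant measures for $C^r$ one-dimensional maps}, arXiv:2410.23021.

\bibitem[DL1]{DL1} A. Delplanque, H. Li, \emph{Continuity of Lyapunov exponents for $C^r$ one-dimensional maps}, arXiv:2510.18804.

\bibitem[DL2]{DL2} A. Delplanque, H. Li, \emph{Strong positive recurrence for strongly entropy expanding maps}, arXiv:2610.29814.

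\bibitem[DT]{DT} N. Dobbs, M. Todd, \emph{Free energy and equilibrium states for families of interval maps}, Mem. Amer. Math. Soc. 286 (2023); arXiv:1512.09245.

\bibitem[DM]{DM} T. Downarowicz, A. Maass, \emph{Smooth interval maps have symbolic extensions: the antarctic theorem}, Invent. Math. 176 (2009).

\bibitem[IT]{IT} G. Iommi, M. Todd, \emph{Natural equilibrium states for multimodal maps}, Comm. Math. Phys. 300 (2010); arXiv:0907.2406.

\bibitem[Ka]{Ka} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980).

\bibitem[MS]{MS} N. Makarov, S. Smirnov, \emph{On ``thermodynamics'' of rational maps I. Negative spectrum}, Comm. Math. Phys. 211 (2000).

\bibitem[MU]{MU} R.~D. Mauldin, M. Urba\'nski, \emph{Graph Directed Markov Systems}, Cambridge Tracts in Math. 148, Cambridge Univ. Press, 2003.

\bibitem[PS]{PS} Ya. Pesin, S. Senti, \emph{Equilibrium measures for maps with inducing schemes}, J. Mod. Dyn. 2 (2008).

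\bibitem[Pi]{Pi} V. Pinheiro, \emph{Expanding measures}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 28 (2011).

\bibitem[Pr]{Pr} F. Przytycki, \emph{Lyapunov characteristic exponents are nonnegative}, Proc. Amer. Math. Soc. 119 (1993).

\bibitem[PRL]{PRL} F. Przytycki, J. Rivera-Letelier, \emph{Geometric pressure for multimodal maps of the interval}, Mem. Amer. Math. Soc. 259 (2019), no. 1246.

\bibitem[Rue]{Rue} D. Ruelle, \emph{An inequality for the entropy of differentiable maps}, Bol. Soc. Brasil. Mat. 9 (1978).

\bibitem[Ru1]{Ru1} S. Ruette, \emph{Mixing $C^r$ maps of the interval without maximal measure}, Israel J. Math. 127 (2002).

\bibitem[Ru2]{Ru2} S. Ruette, \emph{Chaos on the Interval}, Univ. Lecture Ser. 67, Amer. Math. Soc., 2017.

\bibitem[Sa1]{Sa1} O. Sarig, \emph{Thermodynamic formalism for countable Markov shifts}, Ergodic Theory Dynam. Systems 19 (1999).

\bibitem[Sa2]{Sa2} O. Sarig, \emph{Existence of Gibbs measures for countable Markov shifts}, Proc. Amer. Math. Soc. 131 (2003).

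\bibitem[Ta]{Ta} H. Takahasi, \emph{Equilibrium states at freezing phase transition in unimodal maps with flat critical point}, arXiv:1707.06435.

\bibitem[Yom]{Yom} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987).

\bibitem[You]{You} L.-S. Young, \emph{Recurrence times and rates of mixing}, Israel J. Math. 110 (1999).

\bibitem[Z]{Z} R. Zweim\"uller, \emph{Invariant measures for general(ized) induced transformations}, Proc. Amer. Math. Soc. 133 (2005).

\end{thebibliography}

\end{document}
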